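\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Calg}{\C\textup{-alg}}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Regular Maps to Even-Dimensional Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact connected oriented nonsingular real algebraic variety of even dimension $n$. The degree of a regular map $X\to S^n$ is known to be the intersection number of $X$ with an algebraic cycle on its complexification. We prove that, conversely, twice any such number is the degree of a regular map, and that the factor two cannot be removed in general. In particular, twice every Pontryagin number of $X$ is a degree. This proves a conjecture of Bochnak and Kucharz, which was known in dimension four. For $X$ of any dimension, we determine which maps to an even-dimensional sphere become homotopic to regular maps after composition with a self-map of nonzero degree. The proofs rest on an explicit regular map from the complex affine quadric to the real sphere.
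\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $X\subset\R^N$ be a compact connected oriented nonsingular real algebraic variety of dimension $n\ge1$, and let $S^n\subset\R^{n+1}$ be the unit sphere. A map $X\to S^n$ is \textit{regular} if its components are quotients of polynomials whose denominators do not vanish on $X$. By Hopf's theorem, continuous maps $X\to S^n$ are classified up to homotopy by their degree. Which degrees are attained by regular maps? We write
$$\Deg(X)=\{\deg f\mid f:X\to S^n\textup{ is regular}\}\subseteq\Z.$$
This set also governs approximation, since a smooth map to a sphere is a $C^\infty$ limit of regular maps as soon as it is homotopic to a regular map \cite[Corollary 1.5]{BK22}.

When $n$ is odd, $\Deg(X)$ is $\Z$ or $2\Z$ (\cite{BK87}, see \cite[Theorem 1.8]{BK22}). When $n=2m$ is even, there is an obstruction from complex geometry. Choose a smooth projective variety $V$ over $\R$ with $V(\R)=X$. Then $X$ is a middle-dimensional cycle in $V(\C)$, and we set
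$$C(X)=\{Z\cdot X\mid Z\textup{ is an algebraic cycle of dimension $m$ on }V_\C\}\subseteq\Z.$$
One has $\Deg(X)\subseteq C(X)$ (cf. \cite{BK88,BBK}), and the group $C(X)$ is often zero. Recall that an \textit{algebraic model} of a closed manifold $M$ is a nonsingular real algebraic variety diffeomorphic to $M$. The following is known.

\begin{theorem}[{\cite[Theorem 1.10]{BK22}}]\label{thm_known}
Let $M$ be a closed connected oriented manifold of even dimension $n$. If $4$ divides $n$, assume that $M\sqcup M$ is an oriented boundary. Then $M$ has an algebraic model $X$ with $\Deg(X)=0$.
\end{theorem}

Bochnak and Kucharz predicted that the boundary condition is necessary.

\begin{conjecture}[{Bochnak--Kucharz, \cite[Conjecture III]{BK22}}]\label{conj_BK}
Let $M$ be a closed connected oriented manifold of dimension $4k$. If $M$ has an algebraic model $X$ such that every regular map $X\to S^{4k}$ is null homotopic, then $M\sqcup M$ is an oriented boundary.
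\end{conjecture}

They proved the four-dimensional case in \cite{BK88}, where they showed that $\Deg(X)$ contains six times the signature. That dimension is special, because $S^4$ is the quaternionic projective line and maps to it can be produced from vector bundles. As far as we know, all the cases $k\ge2$ have remained open.

We will show that algebraic cycles determine $\Deg(X)$ up to a factor of two in every even dimension.

\begin{theorem}\label{MainThm}
Let $X$ be a compact connected oriented nonsingular real algebraic variety of even dimension $n\ge2$. Then $\Deg(X)$ is a subgroup of $\Z$, and
$$2\,C(X)\subseteq\Deg(X)\subseteq C(X).$$
In particular, twice every Pontryagin number of $X$ is the degree of a regular map $X\to S^n$.
\end{theorem}

For $n=4$ the last statement recovers the result of \cite{BK88}, since $p_1$ is three times the signature. The factor two is needed in every dimension divisible by four (Proposition \ref{prop_sharp}). We do not decide in general which of the two possible groups occurs; see \cite{Ban26} for recent work on the parity of the degree.

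\begin{corollary}\label{cor_conj}
Conjecture \ref{conj_BK} is true. More precisely, a closed connected oriented manifold $M$ of dimension $n\ge1$ has an algebraic model on which all regular maps to $S^n$ are null homotopic if and only if $n$ is even and all Pontryagin numbers of $M$ vanish.
\end{corollary}

Our strategy is to pass through the \textit{complex sphere}
$$\Sigma^n=\{\zeta\in\C^{n+1}\mid \zeta_0^2+\cdots+\zeta_n^2=1\},$$
viewed as a real algebraic variety. A complex subvariety in general position meets $X$ in finitely many points. A standard argument from commutative algebra turns its local equations into a regular map $X\to\Sigma^n$ of the expected degree.

The difficulty is to return from $\Sigma^n$ to $S^n$, since the usual retraction $\re\zeta/|\re\zeta|$ involves a square root. Instead, we project $\Sigma^n$ stereographically from an imaginary point at infinity and take the real part. A cancellation along the polar divisor makes this a regular map $\Sigma^n\to S^n$. For even $n$, its restriction to $S^n$ has degree $\pm2$.

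\subsection{Varieties of Higher Dimension}
The same strategy applies when the source has any dimension. Let $s$ be a generator of $H^{2m}(S^{2m},\Z)$, and let $\beta$ be a generator of the reduced complex $K$-group of $S^{2m}$. Let $[k]$ denote a self-map of the sphere of degree $k$. We write $K_{alg}(X)\subseteq K(X)$ for the subgroup generated by algebraic complex vector bundles. The cohomology classes called $\C$-algebraic are recalled in Section \ref{sec_cycles}.

\begin{theorem}\label{thm_general}
Let $X$ be a compact nonsingular real algebraic variety of any dimension, and let $f:X\to S^{2m}$ be continuous, with $m\ge1$. The following are equivalent.
\begin{itemize}
\item[(1)] For some $k\neq0$, the map $[k]\circ f$ is homotopic to a regular map.
\item[(2)] For some $N\neq 0$, the class $Nf^*s$ is $\C$-algebraic.
\item[(3)] For some $N\neq0$, the class $Nf^*\beta$ lies in $K_{alg}(X)$.
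\end{itemize}
If $N$ is as in \textup{(3)}, one can take $k=2N(m-1)!$ in \textup{(1)}.
\end{theorem}

\section{Complex Cycles on Real Varieties}\label{sec_cycles}
In this section, we fix notation and recall the known obstruction. Real algebraic varieties and regular maps are understood as in \cite{BCR}. A map to $\C^N$ is regular if its real and imaginary parts are. For $w\in\C^N$ we write $w\cdot w=\sum w_j^2$ and $|w|^2=\sum|w_j|^2$.

Let $X$ be compact and nonsingular. By resolution of singularities, there is a smooth projective variety $V$ over $\R$ such that $V(\R)=X$ is Zariski dense in $V$. Removing the divisor cut out by the sum of the squares of the homogeneous coordinates, we get an affine open subset $U\subseteq V$ which contains $X$. Functions on $U_\C$ restrict to regular maps $X\to\C$.

\begin{definition}[\cite{BBK}]\normalfont
A class in $H^{2m}(X,\Z)$ is \textit{$\C$-algebraic} if it is the restriction of the class of an algebraic cycle of codimension $m$ on $V_\C$. These classes form a subgroup $H^{2m}_{\Calg}(X,\Z)$.
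\end{definition}

In the situation of Theorem \ref{MainThm}, the group $C(X)$ consists of the values of the classes in $H^n_{\Calg}(X,\Z)$ on $[X]$.

Let $Q\subset\mathbb P^{2m+1}$ be the real quadric $\zeta_0^2+\cdots+\zeta_{2m}^2=t^2$, so that $Q(\R)=S^{2m}$. The linear subspace
\begin{equation}\label{eqn_plane}
\Pi=\{\zeta_0=t,\ \ \zeta_{2j-1}=i\zeta_{2j}\textup{ for }1\le j\le m\}\subset Q_\C
\end{equation}
meets $S^{2m}$ transversely in a single point. So its class restricts to $\pm s$.

\begin{proposition}[cf. \cite{BK88,BBK}]\label{prop_obstruction}
If $f:X\to S^{2m}$ is regular, then $f^*s$ is $\C$-algebraic.
\end{proposition}
\begin{proof}
The map $f$ extends to a morphism to $Q$ on a Zariski open subset of $V$ containing $X$. Let $\Gamma\subset V\times Q$ be the closure of its graph. On that open subset, the class $\Gamma^*[\Pi]\in\CH^m(V_\C)$ is the ordinary pullback of $[\Pi]$. Hence it restricts to $\pm f^*s$ on $X$.
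\end{proof}

\section{The Complex Sphere}
In this section, we construct the regular map $\Sigma^n\to S^n$. We identify $S^n\subset\R^n\times\R$ with $\R^n\cup\{\infty\}$ by the stereographic projection $(\xi,t)\mapsto\xi/(1-t)$. Suppose $v\in\R^n$ and $a,b\ge0$ satisfy $|v|^2=ab$ and $a+b>0$. Then
\begin{equation}\label{eqn_stereo}
\frac{(2v,\ b-a)}{a+b}\in S^n
\end{equation}
corresponds to $v/a$ if $a\neq0$, and to $\infty$ if $a=0$.

\subsection{A Key Lemma}
\begin{lemma}\label{lemma_key}
Let $Y$ be a real algebraic variety, and let $w:Y\to\C^n$ and $g,h:Y\to\C$ be regular maps with
$$w\cdot w=gh.$$
Assume that $w$ and $g$ have no common zero. Then $\re(w/g)$, extended by $\infty$ on the zero set of $g$, is a regular map $Y\to S^n$.
\end{lemma}
\begin{proof}
Consider the real-valued regular maps
$$v=\re(\bar g w),\qquad a=|g|^2,\qquad b=\tfrac12\big(|w|^2+\re(\bar g h)\big).$$
Using $w\cdot w=gh$, we get
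$$4|v|^2=\bar g^2(w\cdot w)+2|g|^2|w|^2+g^2\,\overline{w\cdot w}
=|g|^2\big(\bar gh+2|w|^2+g\bar h\big)=4ab.$$
We have $b\ge0$, because $|\bar gh|=|w\cdot w|\le|w|^2$. At a point where $a=0$, we have $b=|w|^2/2>0$. So $a+b$ is positive on $Y$, and \eqref{eqn_stereo} defines a regular map. It equals $v/a=\re(w/g)$ where $g\neq0$, and $\infty$ elsewhere.
\end{proof}

\subsection{A Map of Degree Two}
\begin{theorem}\label{thm_degreetwo}
Let $n\ge2$ be even. There is a regular map $R:\Sigma^n\to S^n$ whose restriction to $S^n$ has degree two.
\end{theorem}
\begin{proof}
On $\Sigma^n$, put
$$w=(\zeta_2,\ldots,\zeta_n,i),\qquad g=\zeta_0+i\zeta_1,\qquad h=-\zeta_0+i\zeta_1.$$
Then $w\cdot w=\zeta_2^2+\cdots+\zeta_n^2-1=-\zeta_0^2-\zeta_1^2=gh$, and $w$ never vanishes. By Lemma \ref{lemma_key}, $R=\re(w/g)$ is a regular map $\Sigma^n\to S^n$.

To find the degree, we count the preimages of $0\in\R^n$ in $S^n$. They lie in the open set $\{g\neq0\}$. This set is the product of a ball and a circle, with coordinates $u=(\zeta_2,\ldots,\zeta_n)$ and $\theta=\arg g$. In these coordinates
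$$R(u,\theta)=\frac{(u\cos\theta,\ \sin\theta)}{\sqrt{1-|u|^2}}.$$
The zeros are $(0,0)$ and $(0,\pi)$, and the Jacobian matrices there are $I_n$ and $-I_n$. So the degree is $\pm(1+(-1)^n)=\pm2$. We fix the sign by composing with a reflection if necessary.
\end{proof}

A point of $\Sigma^n$ has the form $p+iq$ with $p,q\in\R^{n+1}$, $p\cdot q=0$ and $|p|^2=1+|q|^2$. The points $\sqrt{1+t^2|q|^2}\,p/|p|+itq$, for $0\le t\le1$, stay in $\Sigma^n$. Therefore
\begin{equation}\label{eqn_retract}
\zeta\mapsto\re\zeta/|\re\zeta|
\end{equation}
is a deformation retraction of $\Sigma^n$ onto $S^n$.

\begin{corollary}\label{cor_double}
Let $n\ge 2$ be even, let $X$ be a real algebraic variety, and let $\psi:X\to S^n$ be continuous. Suppose $\psi$ is homotopic in $\Sigma^n$ to a regular map $F:X\to\Sigma^n$. Then $[2]\circ\psi$ is homotopic to a regular map $X\to S^n$.
\end{corollary}
\begin{proof}
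The regular map $R\circ F$ is homotopic to $R|_{S^n}\circ\psi$, and $R|_{S^n}$ is homotopic to $[2]$.
\end{proof}

\section{Ideals and Vector Bundles}
In this section, we produce regular maps to $\Sigma^{2m}$ and prove Theorem \ref{thm_general}. Throughout, $X$ is a compact real algebraic variety, and $A$ is the ring of regular maps $X\to\C$.

The ring $A$ is a localization of a finitely generated algebra, so it is Noetherian. If an ideal of $A$ has no zero on $X$, then by compactness it contains a nowhere vanishing function $\sum a_j\bar a_j$, which is a unit. Hence the maximal ideals of $A$ are exactly the points of $X$. We denote localization at $p\in X$ by a subscript $p$.

\subsection{The Map Attached to an Ideal}
The algebraic half of the next lemma is a standard device in the theory of complete intersections. See Mohan Kumar \cite{MK}, and Asok--Fasel \cite{AF} for its interpretation as a map to a quadric.

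\begin{lemma}\label{lemma_ideal}
Let $I\subseteq A$ be an ideal with zero set $T\subseteq X$. Suppose $x_1,\ldots,x_m\in I$ generate $I_p$ for every $p\in T$, and write $x=(x_1,\ldots,x_m)$. Let $\tau:X\to\R$ be a continuous function which is negative on $T$ and positive on $x^{-1}(0)\setminus T$. Then
$$\psi=\frac{(x,\tau)}{|(x,\tau)|}:X\to S^{2m}\subset\C^m\times\R$$
is homotopic in $\Sigma^{2m}$ to a regular map.
\end{lemma}
\begin{proof}
Consider the finitely generated module $L=I/(x_1,\ldots,x_m)$. For $p\in T$ we have $L_p=0$, and for $p\notin T$ we have $I_p=A_p$. So $L=IL$. By Nakayama's lemma, there is $z\in I$ with
\begin{equation}\label{eqn_nakayama}
(1-z)I\subseteq(x_1,\ldots,x_m).
\end{equation}
In particular, $z(1-z)=\sum x_jy_j$ for some $y_j\in A$. Note that $z=0$ on $T$. At a point of $x^{-1}(0)\setminus T$ some element of $I$ is nonzero, so \eqref{eqn_nakayama} gives $z=1$ there.

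Define a regular map to $\C^{2m+1}$ by
$$F=\big(x_1+y_1,\ -i(x_1-y_1),\ \ldots,\ x_m+y_m,\ -i(x_m-y_m),\ 2z-1\big).$$
Then $F\cdot F=4\sum x_jy_j+(2z-1)^2=1$, so $F$ takes values in $\Sigma^{2m}$. Under the identification $\R^{2m+1}=\C^m\times\R$,
$$\re F=(x+\bar y,\ 2\re z-1).$$
In view of \eqref{eqn_retract}, it is enough to join $\re F$ to $(x,\tau)$ through nowhere vanishing maps.

First, consider $(x+t\bar y,\ 2\re z-1)$ for $0\le t\le1$. At a zero we would have $1-z=\bar z$ and $x=-t\bar y$. This gives
$$\tfrac14\le|z|^2=\textstyle\sum x_jy_j=-t|y|^2,$$
which is impossible. Next, $2\re z-1$ and $\tau$ are nonzero and have the same sign at every zero of $x$. So the linear homotopy from $(x,2\re z-1)$ to $(x,\tau)$ does not vanish either.
\end{proof}

\subsection{Algebraic Vector Bundles}
An \textit{algebraic} complex vector bundle on $X$ is the image of an idempotent matrix with entries in $A$. Its regular sections form a finitely generated projective $A$-module. Its dual is algebraic, and so is the complement given by the kernel of the idempotent. Continuous sections are uniform limits of regular ones, as one sees by applying the idempotent to polynomial approximations. We recall a well-known consequence (cf. \cite[Chapter 12]{BCR}).

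\begin{lemma}\label{lemma_stable}
A topological complex vector bundle $\xi$ on $X$ whose class lies in $K_{alg}(X)$ is isomorphic to an algebraic bundle.
\end{lemma}
\begin{proof}
Since algebraic bundles have algebraic complements, $\xi\oplus\C^r$ is isomorphic to an algebraic bundle $\eta$ for some $r$. So $\xi$ is the kernel of a continuous surjection $\eta\to\C^r$. A close regular approximation is again surjective, and its kernel is isomorphic to $\xi$. The corresponding map of projective $A$-modules is surjective at every maximal ideal, so it splits. Hence its kernel is algebraic.
\end{proof}

\begin{proposition}\label{prop_bundle}
Let $E^0$ be a complex vector bundle of rank $m$ on $S^{2m}$ with $c_m(E^0)=ds$. Let $f:X\to S^{2m}$ be a continuous map such that $f^*E^0$ is isomorphic to an algebraic bundle $E$. Then $[2d]\circ f$ is homotopic to a regular map.
\end{proposition}
\begin{proof}
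Choose a smooth section $\sigma^0$ of $E^0$ transverse to the zero section. Choose sections $\alpha_1^0,\ldots,\alpha_m^0$ of the dual bundle which form a basis at each of the finitely many zeros of $\sigma^0$. There is a continuous function $\tau^0$ on $S^{2m}$ such that
\begin{itemize}
\item[(i)] $\alpha^0_1,\ldots,\alpha^0_m$ form a basis wherever $\tau^0\le0$, and
\item[(ii)] $\sigma^0\neq0$ wherever $\tau^0\ge0$.
\end{itemize}
Put $x^0_j=\alpha^0_j(\sigma^0)$. By (i) and (ii), the map $(x^0,\tau^0)$ has no zero, so it defines a self-map $\psi^0$ of $S^{2m}$. The preimage of $(0,-1)$ is the zero set of $\sigma^0$, and the local degrees are the indices of $\sigma^0$, up to a common sign. Thus $\deg\psi^0=\pm d$.

Now put $\tau=\tau^0\circ f$, and approximate $f^*\sigma^0$ and $f^*\alpha_j^0$ by regular sections $\sigma$ of $E$ and $\alpha_j$ of its dual. Put $x_j=\alpha_j(\sigma)$. Since $X$ is compact, for a close enough approximation the conditions (i) and (ii) hold for $(\sigma,\alpha,\tau)$, and the normalization $\psi$ of $(x,\tau)$ is homotopic to $\psi^0\circ f$.

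Let $I\subseteq A$ be the ideal generated by the values on $\sigma$ of all regular sections of the dual of $E$. It contains the $x_j$, and its zero set is $T=\sigma^{-1}(0)$. If $p\in T$, then $\tau(p)<0$ by (ii). By (i), the $\alpha_j$ then form a basis of the dual module over $A_p$, so the $x_j$ generate $I_p$. If $p\in x^{-1}(0)\setminus T$, then the $\alpha_j$ do not form a basis at $p$, so $\tau(p)>0$.

Therefore Lemma \ref{lemma_ideal} applies. By Corollary \ref{cor_double}, the map $[2]\circ\psi\simeq[\pm2d]\circ f$ is homotopic to a regular map. A reflection corrects the sign.
\end{proof}

\subsection*{Proof of Theorem \ref{thm_general}}
Since $([k]\circ f)^*s=kf^*s$, Proposition \ref{prop_obstruction} shows that (1) implies (2).

Assume (2). The Chern character $K_0(V_\C)\otimes\Q\to\CH^*(V_\C)\otimes\Q$ is an isomorphism \cite[Example 15.2.16]{Fulton}. A vector bundle on $V_\C$ is given by an idempotent matrix on the affine open set $U_\C$, so it restricts to an algebraic bundle on $X$. Hence some element of $K_{alg}(X)\otimes\Q$ has Chern character $f^*s=\pm\ch(f^*\beta)$. The topological Chern character is injective on $K(X)\otimes\Q$, so (3) follows.

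Assume (3). Since $\pi_{2m}(BU(m))\to\pi_{2m}(BU)$ is an isomorphism, there is a bundle $E^0$ of rank $m$ on $S^{2m}$ with class $m+N\beta$. By Bott's theorem, $c_m(E^0)=\pm N(m-1)!\,s$. By Lemma \ref{lemma_stable}, $f^*E^0$ is isomorphic to an algebraic bundle. So Proposition \ref{prop_bundle} gives (1) with $k=\pm2N(m-1)!$, and a reflection corrects the sign.\qed

\begin{corollary}
Let $X$ be compact and nonsingular of dimension at most $4m-2$. Then the classes $f^*s$ of regular maps $f:X\to S^{2m}$ generate a subgroup of finite index in $H^{2m}_{\Calg}(X,\Z)$.
\end{corollary}
\begin{proof}
By a theorem of Serre \cite[Chapter V]{Serre}, on a finite complex of dimension at most $4m-2$, every integral class of degree $2m$ has a positive multiple of the form $f^*s$ with $f$ continuous. Apply Theorem \ref{thm_general} to such maps for a finite set of generators of $H^{2m}_{\Calg}(X,\Z)$.
\end{proof}

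\section{Degrees of Regular Maps}
In this section, we prove Theorem \ref{MainThm}. So $X$ is compact, connected, oriented and nonsingular of dimension $n=2m$. Theorem \ref{thm_general} already shows that $\Deg(X)\neq0$ whenever $C(X)\neq0$. To get the factor two, we apply Lemma \ref{lemma_ideal} directly to the ideal of a cycle. There are three steps.

\subsection*{Step 1. Adding Regular Maps.}
The following fact is known in greater generality \cite{Ban24}. We include the short proof in our case.

\begin{lemma}\label{lemma_group}
$\Deg(X)$ is a subgroup of $\Z$.
\end{lemma}
\begin{proof}
Constant maps and reflections show that $\Deg(X)$ contains $0$ and is stable under change of sign. Let $f_1,f_2:X\to S^n$ be regular. By Sard's theorem, after rotating each of them we may assume that the fibers $f_1^{-1}(\infty)$ and $f_2^{-1}(\infty)$ are finite and disjoint.

The translation action $\R^n\times S^n\to S^n$ is regular. Indeed, $(\xi,t)\in S^n$ has the form \eqref{eqn_stereo} with $(v,a,b)=(\xi,1-t,1+t)$. Translation by $c$ replaces this triple by $(v+ac,\ a,\ b+2v\cdot c+a|c|^2)$, which again satisfies the conditions stated before \eqref{eqn_stereo}. So $f_1+f_2$ is regular on the Zariski open sets $\{f_1\neq\infty\}$ and $\{f_2\neq\infty\}$, and these cover $X$.

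The fiber of $f_1+f_2$ over $\infty$ is the union of the two fibers. Near a point of $f_1^{-1}(\infty)$, the homotopy $f_1+tf_2$ shows that $f_1+f_2$ and $f_1$ have the same local degree. The same holds for $f_2$. Hence $\deg(f_1+f_2)=\deg f_1+\deg f_2$.
\end{proof}

\subsection*{Step 2. Cycles in Good Position.}
We say that a closed subvariety $Z\subset V_\C$ is in \textit{good position} if $Z\cap X$ is finite, and at each of its points $Z$ is smooth of dimension $m$ and transverse to $X$. In this case, $Z\cdot X$ denotes the sum of the local intersection signs.

\begin{lemma}\label{lemma_moving}
The group $C(X)$ is generated by numbers $Z\cdot X$ with $Z$ in good position.
\end{lemma}

This is a transversality argument, which we give in the Appendix.

\subsection*{Step 3. From a Cycle to a Regular Map.}
\begin{proposition}\label{prop_cycle}
If $Z$ is in good position, then $2\,(Z\cdot X)\in\Deg(X)$.
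\end{proposition}
\begin{proof}
Let $J$ be the ideal of $Z\cap U_\C$ in the coordinate ring of $U_\C$, and let $I=JA$. The zero set of $I$ is the finite set $T=Z\cap X$. Let $x_1,\ldots,x_m$ be general linear combinations of a set of generators of $J$. At each $p\in T$ their differentials are independent, so they generate $J$ in the local ring of $U_\C$ at $p$. Hence they generate $I_p$.

In particular, the points of $T$ are isolated in the zero set of $x$ on $X$. So we can choose a function $\tau$ as in Lemma \ref{lemma_ideal}, and we get a map $\psi:X\to S^n$. The fiber of $\psi$ over $(0,-1)$ is $T$. Up to a common sign, the local degree at $p$ is the sign of the real isomorphism $dx:T_pX\to\C^m$. Since $dx$ is a complex trivialization of the normal space of $Z$ at $p$, this is the local intersection sign. Thus $\deg\psi=\pm Z\cdot X$.

By Lemma \ref{lemma_ideal} and Corollary \ref{cor_double}, there is a regular map of degree $\pm2\,(Z\cdot X)$. We conclude by Lemma \ref{lemma_group}.
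\end{proof}

\subsection*{Proof of Theorem \ref{MainThm}}
Proposition \ref{prop_obstruction} gives $\Deg(X)\subseteq C(X)$. Lemma \ref{lemma_group}, Lemma \ref{lemma_moving} and Proposition \ref{prop_cycle} show that $\Deg(X)$ is a group containing $2\,C(X)$.

The tangent bundle of $V_\C$ restricts to $TX\otimes\C$ on $X$. So
$$p_j(X)=(-1)^jc_{2j}(V_\C)|_X,$$
and every monomial in the Pontryagin classes is $\C$-algebraic. Hence all Pontryagin numbers of $X$ lie in $C(X)$.\qed

\subsection*{Proof of Corollary \ref{cor_conj}}
By Wall's theorem \cite{Wall}, a closed oriented manifold is an oriented boundary if and only if its Pontryagin and Stiefel--Whitney numbers vanish. The Stiefel--Whitney numbers of $M\sqcup M$ always vanish. So $M\sqcup M$ bounds if and only if all Pontryagin numbers of $M$ vanish.

Suppose $M$ has a model $X$ with $\Deg(X)=0$. Then $n$ is even, since $2\in\Deg(X)$ in odd dimensions \cite{BK87}. By Theorem \ref{MainThm}, the Pontryagin numbers of $M$ vanish, which proves Conjecture \ref{conj_BK}. The converse is Theorem \ref{thm_known}.\qed

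\subsection*{The Factor Two}
Both bounds in Theorem \ref{MainThm} are attained. The upper one is attained by $X=S^n$. For the lower one we use a product of spheres (compare \cite{Ban26}).

\begin{proposition}\label{prop_sharp}
Let $m\ge2$ be even, and let $X=(S^2)^m$. Then $C(X)=\Z$ and $\Deg(X)=2\Z$.
\end{proposition}
\begin{proof}
Take for $V$ the product of $m$ real quadric surfaces, so that $V_\C=(\mathbb P^1\times\mathbb P^1)^m$. Let $a_j,b_j$ be the classes of the two rulings of the $j$-th factor. Complex conjugation exchanges them, and we may assume that their values on the $j$-th sphere are $1$ and $-1$. The squarefree monomials of degree $m$ in these classes form a basis of $\CH^m(V_\C)$. Such a monomial vanishes on $[X]$ unless it contains exactly one class from each pair. In that case its value is $(-1)^l$, where $l$ is the number of factors $b_j$. In particular, $C(X)=\Z$.

The subspace $\Pi$ in \eqref{eqn_plane} meets its conjugate in a point. This point has even codimension in $\Pi$, so the two subspaces belong to the same family of maximal linear subspaces of $Q_\C$. Thus $[\Pi]$ is invariant under conjugation.

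Now let $f:X\to S^{2m}$ be regular. The correspondence $\Gamma$ in the proof of Proposition \ref{prop_obstruction} is defined over $\R$, so $c=\Gamma^*[\Pi]$ is invariant too. A monomial with value $(-1)^l$ is conjugate to a different monomial, with value $(-1)^{m-l}=(-1)^l$, and the two have the same coefficient in $c$. Hence $\deg f=\pm\langle c,[X]\rangle$ is even. Theorem \ref{MainThm} then gives $\Deg(X)=2\Z$.
\end{proof}

\section*{Appendix: Moving Cycles into Good Position}
We deduce Lemma \ref{lemma_moving} from the main theorem of \cite{KV}.

\begin{theorem}[Koll\'ar--Voisin, \cite{KV}]\label{thm_KV}
The Chow group of a smooth complex projective variety $P$ is generated by classes $\phi_*(D_1\cdots D_r)$, where $Y$ is a smooth projective variety, $\phi:Y\to P$ is flat, and the $D_j$ are divisor classes on $Y$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lemma_moving}]
It suffices to treat an $m$-dimensional class $\phi_*(D_1\cdots D_r)$ on $V_\C$ as in Theorem \ref{thm_KV}. Every divisor class is a difference of very ample ones, so we may assume that the $D_j$ are very ample. Let $e$ be the dimension of the fibers of $\phi$. Then $r=m+e$.

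Let $V^\circ\subseteq V_\C$ be a dense Zariski open set over which $\phi$ is smooth. Since $X$ is connected, nonsingular and Zariski dense, $X\setminus V^\circ$ has dimension less than $n=2m$. Consider the following semialgebraic sets, whose dimensions are taken over $\R$:
\begin{itemize}
\item[(1)] $B_1=\phi^{-1}(X\setminus V^\circ)$, of dimension less than $n+2e=2r$;
\item[(2)] $B_2=\phi^{-1}(X\cap V^\circ)$, a submanifold of dimension $2r$;
\item[(3)] $B_3=\{(y,y')\mid y\neq y',\ \phi(y)=\phi(y')\in X\}$, of dimension at most $n+4e<4r$.
\end{itemize}

Let $W$ be the zero locus of a section $\sigma$ of $\bigoplus_j\mathcal O_Y(D_j)$. By very ampleness, vanishing at one point imposes $2r$ independent real linear conditions on $\sigma$, and vanishing at two distinct points imposes $4r$. We apply Bertini's theorem, a dimension count and Sard's theorem. For almost every $\sigma$, the variety $W$ is smooth of dimension $m$ and represents $D_1\cdots D_r$. Moreover, $W$ misses $B_1$, it is transverse to $B_2$, and $W\times W$ misses $B_3$.

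It follows that $W\cap\phi^{-1}(X)=W\cap B_2$ is compact and discrete, hence finite. Let $y$ be one of its points, and let $p=\phi(y)$. Then
$$T_yY=T_yW\oplus T_yB_2,\qquad T_yB_2=d\phi^{-1}(T_pX).$$
So $d\phi$ maps $T_yW$ isomorphically onto a complement of $T_pX$. Also, $y$ is the only point of $W$ over $p$, because $W\times W$ misses $B_3$. The proper map $\phi|_W$ is therefore a closed immersion over a neighborhood of $p$.

Consequently, $Z=\phi(W)$ is in good position. The intersection number of $\phi_*[W]$ with $X$ is the sum of the local signs at the points $p$, which is $Z\cdot X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A. Asok and J. Fasel, \emph{Euler class groups and motivic stable cohomotopy}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{Ban24} J. Banecki, \emph{Algebraic homotopy classes}, arXiv:2402.05205.

\bibitem{Ban26} J. Banecki, \emph{Invariants of real affine varieties based on their complexifications}, arXiv:2605.22941.

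\bibitem{BBK} J. Bochnak, M. Buchner and W. Kucharz, \emph{Vector bundles over real algebraic varieties}, $K$-Theory \textbf{3} (1989), 271--298.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{BK87} J. Bochnak and W. Kucharz, \emph{Realization of homotopy classes by algebraic mappings}, J. Reine Angew. Math. \textbf{377} (1987), 159--169.

\bibitem{BK88} J. Bochnak and W. Kucharz, \emph{On real algebraic morphisms into even-dimensional spheres}, Ann. of Math. \textbf{128} (1988), 415--433.

\bibitem{BK22} J. Bochnak and W. Kucharz, \emph{On approximation of maps into real algebraic homogeneous spaces} (with an appendix by J. Koll\'ar), J. Math. Pures Appl. \textbf{161} (2022). Theorem numbers refer to arXiv:2011.06637.

\bibitem{Fulton} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{KV} J. Koll\'ar and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. \textbf{200} (2024).

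\bibitem{MK} N. Mohan Kumar, \emph{Complete intersections}, J. Math. Kyoto Univ. \textbf{17} (1977), 533--538.

\bibitem{Serre} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. \textbf{58} (1953), 258--294.

\bibitem{Wall} C. T. C. Wall, \emph{Determination of the cobordism ring}, Ann. of Math. \textbf{72} (1960), 292--311.

\end{thebibliography}

\end{document}
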